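\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The asymptotic Halphen problem for higher dimensional varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Halphen's problem on the degree and genus of space curves becomes, in higher dimension, the question of which polynomials are Hilbert polynomials of smooth projective varieties. We solve it asymptotically, with sharp constants, for surfaces and threefolds of degree $d$ and sectional genus $g$ in the range $d\ll g\ll d^2$. In every dimension, we show that large and sufficiently log-concave sequences of Hilbert coefficients occur without gaps. It follows that the number of Hilbert polynomials of smooth $n$-folds of degree $d$ has order $d^{n(n+3)/2}$.
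\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are irreducible and defined over the complex numbers. Let $X\subseteq\PP^N$ be a smooth projective variety of dimension $n$ with hyperplane class $H$. For $0\le j\le n$, let $X_j$ be a general linear section of dimension $j$, and put
$$
e_j=e_j(X):=\chi(\omega_{X_j})=(-1)^j\chi(\cO_{X_j}).
$$
Thus $e_0=d$ is the degree, $e_1=g-1$ where $g$ is the sectional genus, and $e_2=\chi(\cO_{X_2})$. By adjunction and Serre duality,
\begin{equation}\label{eq:hilb}
(-1)^n\chi(\cO_X(-t))=\chi(K_X+tH)=\sum_{j=0}^n e_j\binom{t}{n-j},
\end{equation}
so the \emph{Hilbert coefficients} $e_0,\ldots,e_n$ carry the same information as the Hilbert polynomial. We call a vector in $\ZZ^{n+1}$ \emph{realizable} if it is the vector of Hilbert coefficients of a smooth $n$-fold. After a general projection, this $n$-fold may always be taken in $\PP^{2n+1}$.

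\medskip

The Hilbert polynomials of arbitrary projective schemes are known from the work of Macaulay \cite{Macaulay} and Hartshorne \cite{Hartshorne}. For smooth curves, the corresponding question is the problem of Halphen \cite{Halphen}, which was solved by Gruson--Peskine \cite{GP}. The main point of their solution is that there are no gaps in a wide range: every pair $(d,g)$ with $0\le g\le d(d-3)/6+1$ comes from a smooth curve in $\PP^3$. Nondegenerate curves in larger projective spaces were treated by Rathmann \cite{Rathmann} and Ciliberto \cite{Ciliberto}.

\medskip

For $n\ge2$, most of the work concerns varieties with small invariants, or bounds together with the varieties attaining them. Harris \cite{Harris} extended Castelnuovo's bound to the geometric genus, and Zak \cite{Zak} found asymptotically sharp bounds for many other invariants. Di Gennaro \cite{DiGennaro} proved the sharp inequality $\chi(\cO_X)\ge -d(d-6)/8$ for surfaces of degree $d>25$. Further inequalities come from globally generated bundles on $X$, as in Livorni--Sommese \cite{LS} and Laszlo--Viterbo \cite{LV}. On the side of existence, the geography of surfaces of general type (see Persson \cite{Persson}) prescribes $K_X^2$ and $\chi(\cO_X)$, but not the invariants of an embedding. We know of no analogue of the Gruson--Peskine theorem even for surfaces.

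\medskip

Our main result is an asymptotic solution of the problem for $n=2$ and $n=3$. To state it, normalize the Hilbert coefficients by
$$
\xi_j:=\frac{e_0^{j-1}e_j}{e_1^j}.
$$

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a constant $C>0$ such that the following holds for all positive integers $e_0,e_1$ with $Ce_0\le e_1\le e_0^2/C$.
\begin{enumerate}
\item If $(e_0,e_1,e_2)$ is realizable, then $e_2\ge -e_1$ and $\xi_2\le \frac23+\eps$. Conversely, it is realizable for every integer $e_2$ with
$$
e_2\ge C\quad\text{and}\quad \xi_2\le \tfrac23-\eps .
$$
\item If $(e_0,e_1,e_2,e_3)$ is realizable, then $-\eps\le\xi_2\le\frac23+\eps$ and $-\eps\le\xi_3\le\frac34\xi_2^2+\eps$. Conversely, it is realizable for all integers $e_2,e_3$ with
$$
\eps\le\xi_2\le\tfrac23-\eps\quad\text{and}\quad \eps\le\xi_3\le\tfrac34\xi_2^2-\eps .
$$
\end{enumerate}
\end{theorem}

In particular, there are no congruence conditions in these regions. Since $e_1\le e_0^2/2$ for every $X$, the upper bound imposed on $e_1$ has the best possible order. The existence statements are special cases of a theorem that holds in all dimensions.

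\begin{theorem}\label{thm:exist}
Let $n\ge2$ and $\eps>0$. There is a constant $C=C(n,\eps)$ with the following property. Let $e_0,\ldots,e_n$ be positive integers such that
\begin{equation}\label{eq:large}
e_1\le e_0^2/C,\qquad e_{n-1}\ge Ce_{n-2},\qquad e_n\ge C,
\end{equation}
and put $\rho_j:=e_{j-1}e_{j+1}/e_j^2$. Then $(e_0,\ldots,e_n)$ is realizable in each of the following cases:
\begin{enumerate}
\item[(a)] $\rho_j\le\frac14$ for all $1\le j\le n-1$;
\item[(b)] $\eps\le\rho_j\le\frac{j+1}{j+2}-\eps$ for all $1\le j\le n-1$.
\end{enumerate}
\end{theorem}

In case (a), the ratios $e_{j+1}/e_j$ may have completely different orders of magnitude. In case (b) they are comparable, and the upper bound on $\rho_j$ is better. The next theorem shows that the constant $\frac{j+1}{j+2}$ is optimal for $j=1,2$. It also shows that, up to dimension five, an increasing realizable sequence must be log-concave up to a constant.

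\begin{theorem}\label{thm:ineq}
Let $X\subseteq\PP^N$ be a smooth projective variety of dimension $n\ge 2$ and degree at least two.
\begin{enumerate}
\item We have $\displaystyle -e_1\le e_2\le\frac{2e_1^2}{3e_0}+\frac{e_0}{3}$.
\item If $n\ge3$, then $\displaystyle -e_2\le e_3\le\frac{(3e_2+e_1-2e_0)^2}{12(e_0+e_1)}+\frac{3e_1-e_0}{4}$.
\item If $1\le j\le\min\{4,n-1\}$ and $e_0\le\cdots\le e_j$, then $e_{j-1}e_{j+1}\le C_0e_j^2$ for an absolute constant $C_0$.
\end{enumerate}
\end{theorem}

Part (1) is a direct combination of classical inequalities, and its upper bound is an equality for surfaces in $\PP^3$. For $n\ge4$ we do not determine the exact asymptotic region of realizable vectors (see Section \ref{sec:open}). Still, Theorem \ref{thm:exist} produces a positive proportion of them in every dimension. Let $h_n(d,g)$ be the number of Hilbert polynomials of smooth $n$-folds of degree $d$ and sectional genus $g$, and put $h_n(d):=\sum_g h_n(d,g)$.

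\begin{corollary}\label{cor:count}
Fix $n\ge2$. If $g/d\to\infty$ and $d^2/g\to\infty$, then
$$
h_2(d,g)\sim\frac{2g^2}{3d},\qquad h_3(d,g)\sim\frac{2g^5}{27d^3},\qquad h_n(d,g)\asymp d^{n-1}\Big(\frac gd\Big)^{(n-1)(n+2)/2}.
$$
Moreover, $h_n(d)\asymp d^{n(n+3)/2}$ as $d\to\infty$.
\end{corollary}

Let us outline the proof of Theorem \ref{thm:exist}. In both cases, $X$ is a divisor in the blow-up of an $(n+1)$-fold $Y$ at finitely many points. A point of multiplicity $\mu$ lowers $e_j$ by $\binom{\mu}{j+1}$. In case (a), we build $Y$ from the desired Hilbert polynomial. After a bounded correction of the $e_j$ and the addition of a leading term of degree $n+1$, the polynomial (\ref{eq:hilb}) becomes an Eisenstein polynomial $f$ whose roots are real and negative. We construct an abelian variety $Y$ with real multiplication by $\QQ[t]/(f)$ and ample divisors $D,H$ such that
$$
\chi(D+tH)=f(t).
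$$
Since $f$ is irreducible, $Y$ can be chosen simple. This gives lower bounds for the local positivity of $D$ and $H$ that do not depend on the middle coefficients of $f$. We can therefore undo the correction by blowing up a bounded number of points. In case (b), a theorem of Huh \cite{Huh} provides divisors with approximately the right intersection numbers, and we remove the error by choosing the multiplicities as a solution of a Hilbert--Kamke system. This last step extends the idea of Gruson--Peskine \cite{GP} of adjusting the genus of a curve on a rational surface by sums of squares.

\medskip

Section \ref{sec:prelim} contains the facts on blow-ups, abelian varieties, and sums of powers that we need. In Section \ref{sec:main}, we prove Theorems \ref{thm:exist} and \ref{thm:ineq} and deduce Theorem \ref{thm:main} and Corollary \ref{cor:count}. Some remaining questions are listed in Section \ref{sec:open}.

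\section{Preliminaries}\label{sec:prelim}

From now on, $n\ge2$ and $m:=n+1$. For an integer $\mu\ge0$, we write
$$
\bb(\mu):=\left(\binom{\mu}{1},\binom{\mu}{2},\ldots,\binom{\mu}{m}\right)\in\ZZ^m .
$$
The vectors $\bb(1),\ldots,\bb(m)$ form a unitriangular basis of $\ZZ^m$. Hence, for every integer $M\ge1$,
\begin{equation}\label{eq:residue}
\text{each class in $(\ZZ/M)^m$ is a sum of at most $mM$ vectors $\bb(\mu)$ with $1\le\mu\le m$.}
\end{equation}

\subsection{Divisors on Blow-ups}
Let $Y$ be a smooth projective variety of dimension $m$. Let $\pi\colon\widetilde Y\to Y$ be the blow-up at distinct points $y_1,\ldots,y_\nu$, with exceptional divisors $E_1,\ldots,E_\nu$. For divisors $D,H$ on $Y$, define $\hat e=(\hat e_0,\ldots,\hat e_n)\in\ZZ^m$ by
\begin{equation}\label{eq:ehat}
\chi(K_Y+D+tH)-\chi(K_Y+tH)=\sum_{j=0}^n\hat e_j\binom{t}{n-j}.
\end{equation}

\begin{proposition}\label{prop:blowup}
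Let $\mu_1,\ldots,\mu_\nu\ge0$ be integers. Assume that $\widetilde H:=\pi^*H-\sum E_i$ is very ample, and that $\widetilde D:=\pi^*D-\sum\mu_iE_i$ is base point free and big. Then $\hat e-\sum_i\bb(\mu_i)$ is realizable.
\end{proposition}

\begin{proof}
For a divisor $L$ on $Y$ and integers $a_i\ge0$, we have
$$
\chi\Big(K_{\widetilde Y}+\pi^*L-\sum a_iE_i\Big)=\chi(K_Y+L)-\sum\binom{a_i}{m}.
$$
Indeed, this holds when all $a_i$ vanish, and raising $a_i$ by one lowers the left side by $\chi(\cO_{\PP^n}(a_i-n))=\binom{a_i}{n}$. By Bertini's theorems, a general $X\in|\widetilde D|$ is smooth and irreducible. We embed it by $\widetilde H$. For $t\ge0$, adjunction gives
$$
\chi(K_X+t\widetilde H|_X)=\sum_{j=0}^n\hat e_j\binom{t}{n-j}-\sum_{i=1}^\nu\left[\binom{\mu_i+t}{m}-\binom tm\right].
$$
By Vandermonde's identity, the expression in brackets is $\sum_{j=0}^n\binom{\mu_i}{j+1}\binom{t}{n-j}$. Now compare with (\ref{eq:hilb}).
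\end{proof}

Recall that a divisor $L$ on $Y$ is \emph{$p$-jet ample} if $H^0(Y,L)$ surjects onto $H^0(\cO_Y(L)\otimes\cO_Y/\cI)$ whenever $\cI$ is a product of at most $p+1$ maximal ideals, repetitions allowed. The following fact is standard.

\begin{lemma}\label{lem:jet}
Let $\mu_1,\ldots,\mu_\nu\ge1$. If $L$ is $p$-jet ample with $p\ge1+\sum\mu_i$, then $\pi^*L-\sum\mu_iE_i$ is very ample.
\end{lemma}

\begin{proof}
Put $\cI:=\prod\fm_{y_i}^{\mu_i}$, and let $\zeta\subseteq\widetilde Y$ be a subscheme of length two. The line bundle $\cO_{\widetilde Y}(-\sum\mu_iE_i)$ is $\pi$-very ample with direct image $\cI$. Hence $\cI\to\pi_*\cO_\zeta(-\sum\mu_iE_i)$ is surjective. The target has length two, so it is annihilated by $\fm_x\fm_y$ for some points $x,y\in Y$, possibly equal. By jet ampleness, $H^0(\cI(L))$ surjects onto $H^0((\cI/\cI\fm_x\fm_y)(L))$. Thus $|\pi^*L-\sum\mu_iE_i|$ embeds $\zeta$.
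\end{proof}

We also need a statement that allows many points.

\begin{lemma}\label{lem:grid}
Let $A$ be a very ample divisor on $Y$ with $H^i(Y,aA)=0$ for all $i,a>0$, and put $H:=(m+3)A$. Assume that $Z:=\{y_1,\ldots,y_\nu\}$ is a transversal intersection of $m$ members of $|A|$. Then $\pi^*H-\sum E_i$ is very ample, and $T\pi^*H-\sum\mu_iE_i$ is base point free for all integers $T$ and $\mu_i$ with $0\le\mu_i\le T$.
\end{lemma}

\begin{proof}
The equations of $Z$ embed $\widetilde Y$ in $Y\times\PP^{m-1}$, and $\pi^*A-\sum E_i$ is the pullback of a hyperplane. This gives the first assertion. For $i,j\ge1$, we have $H^{i+j-1}(Y,(m+2-i-j)A)=0$, because either $i+j-1>m$ or $m+2-i-j>0$. The Koszul resolution then shows that $\cI_Z$ is $(m+2)$-regular with respect to $A$. For $S\subseteq Z$, the sheaf $\cI_S/\cI_Z$ has finite support, so $\cI_S$ is $(m+2)$-regular as well. Thus $\cI_S(H)$ is globally generated. The second assertion follows from
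$$
T\pi^*H-\sum_i\mu_iE_i=\sum_{l=1}^T\Big(\pi^*H-\sum_{\mu_i\ge l}E_i\Big),
$$
since each summand on the right is base point free.
\end{proof}

\subsection{Simple Abelian Varieties}
We use a theorem of Ein--K\"uchle--Lazarsfeld \cite[Theorem 3.1]{EKL}. Let $L$ be a nef divisor on a projective variety, and $\alpha>0$. If $L^k\cdot V\ge(k\alpha)^k$ for every subvariety $V$ of dimension $k\ge1$, then the Seshadri constant of $L$ at a very general point is at least $\alpha$.

\begin{lemma}\label{lem:simple}
For each $p\ge0$, there is a constant $c(m,p)$ such that every ample divisor $L$ with $\chi(L)\ge c(m,p)$ on a simple abelian variety $Y$ of dimension $m$ is $p$-jet ample.
\end{lemma}

\begin{proof}
We first bound the degrees of curves; a sharper bound is due to Debarre \cite{Debarre}. Let $\Gamma\subseteq Y$ be an irreducible curve, and let $q_1,\ldots,q_m\colon\Gamma^m\to Y$ be the projections. As $Y$ is simple, the sum map $\sigma:=q_1+\cdots+q_m$ is surjective. The class
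$$
m\sum_iq_i^*L-\sigma^*L\equiv\sum_{i<j}(q_i-q_j)^*L
$$
is nef. Therefore $m!\,\chi(L)=L^m\le(\sigma^*L)^m\le m^m\,m!\,(L\cdot\Gamma)^m$, that is, $L\cdot\Gamma\ge\chi(L)^{1/m}/m$. Cutting a subvariety $V$ of dimension $k\ge 1$ by $k-1$ general members of the very ample system $|3L|$, we get
$$
L^k\cdot V\ge 3^{1-k}\chi(L)^{1/m}/m .
$$
Put $\alpha:=m(p+1)+1$. If $\chi(L)$ is large in terms of $m$ and $p$, then the Seshadri constant of $L$ is at least $\alpha$ at a very general point. By translation, the same holds at every point.

Now take distinct points $y_i$ and integers $a_i\ge1$ with $\sum a_i\le p+1$. Then $\sum(a_i+m-1)<\alpha$. Hence $\pi^*L-\sum(a_i+m-1)E_i$ is a convex combination of the nef divisors $\pi^*L-\alpha E_i$ and $\pi^*L$, in which $\pi^*L$ has positive weight. It is therefore nef and big. Since $K_{\widetilde Y}=(m-1)\sum E_i$, Kawamata--Viehweg vanishing gives $H^1(\widetilde Y,\pi^*L-\sum a_iE_i)=0$. Thus $H^1(Y,\cO_Y(L)\otimes\prod\fm_{y_i}^{a_i})=0$, as required.
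\end{proof}

\subsection{Log-Concave Sequences}
A sequence of positive real numbers $w_0,\ldots,w_m$ is \emph{strictly log-concave} if $w_j^2>w_{j-1}w_{j+1}$ for $0<j<m$. Building on Shephard's work on mixed volumes \cite{Shephard}, Huh \cite[Theorem 21]{Huh} proved that every log-concave sequence of $m+1$ positive integers has a positive multiple that is the sequence of bidegrees of an $m$-dimensional subvariety of $\PP^m\times\PP^m$.

\begin{lemma}\label{lem:huh}
Let $W\subseteq\RR^{m+1}$ be an open set containing a positive strictly log-concave sequence. Then there are a smooth projective $m$-fold $Y$ and classes $F,G$ on $Y$, each a positive real multiple of an ample divisor, such that $(F^j\cdot G^{m-j})_{0\le j\le m}\in W$.
\end{lemma}

\begin{proof}
Choose a rational positive log-concave sequence $w\in W$, and a subvariety of $\PP^m\times\PP^m$ with bidegrees $\lambda w$ for some $\lambda>0$. Let $Y$ be a projective resolution of it. Add a small positive rational multiple of an ample divisor to the pullbacks of the two hyperplane classes, and multiply both by $\lambda^{-1/m}$.
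\end{proof}

We will also use the criterion of Hutchinson \cite{Hutchinson} and Kurtz \cite{Kurtz}: a polynomial $a_0t^m+\cdots+a_m$ with positive coefficients has only real roots if
\begin{equation}\label{eq:kurtz}
a_j^2>4a_{j-1}a_{j+1}\quad\text{for all }0<j<m .
\end{equation}

\subsection{The Hilbert--Kamke Theorem}
Kamke \cite[Kernsatz]{Kamke} proved that there are positive integers $k_0,M$ and positive real numbers $\alpha_1$ and $\alpha_j<\beta_j$ for $2\le j\le m$, all depending only on $m$, with the following property. If $Z_1,\ldots,Z_m$ are integers divisible by $M$ such that
$$
Z_1>\alpha_1\quad\text{and}\quad\alpha_jZ_1^j<Z_j<\beta_jZ_1^j\quad\text{for }2\le j\le m,
$$
then there are integers $\mu_1,\ldots,\mu_{k_0}\ge0$ with $\sum_i\mu_i^j=Z_j$ for $1\le j\le m$. We need a version for binomial coefficients that is uniform in the number of summands.

\begin{lemma}\label{lem:kamke}
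There are positive integers $k,T_0$ and a nonempty open set $U\subseteq\RR^m$ such that the following holds for all integers $q\ge1$ and $T\ge T_0$. Every $z=(z_1,\ldots,z_m)\in\ZZ^m$ with
$$
\Big(\frac{j!\,z_j}{qT^j}\Big)_{1\le j\le m}\in U
$$
is a sum of $qk$ vectors $\bb(\mu)$ with $0\le\mu\le T$.
\end{lemma}

\begin{proof}
Let $U$ be an open ball whose closure lies in the nonempty open set
$$
\Omega:=\{x\in\RR^m\mid 0<x_1<1\text{ and }\alpha_jx_1^j<x_j<\beta_jx_1^j\text{ for }2\le j\le m\},
$$
and put $k:=k_0+mM$. Write $z$ as a sum of $q$ integer vectors whose entries differ from those of $z/q$ by less than one. It suffices to write each such vector $z'$ as a sum of $k$ vectors $\bb(\mu)$ with $0\le\mu\le T$. By (\ref{eq:residue}), we can subtract from $z'$ at most $mM$ vectors $\bb(\mu)$ with $\mu\le m$ to obtain a vector $z''$ divisible by $M$.

Write $x^j=\sum_{i=1}^jc_{ji}\binom xi$, where $c_{ji}\in\ZZ$ and $c_{jj}=j!$, and put $Z_j:=\sum_ic_{ji}z''_i$. The $Z_j$ are divisible by $M$, and the point $(Z_j/T^j)_j$ has distance $O(1/T)$ from $U$, uniformly in $q$ and $z$. If $T_0\ge m$ is large, this point lies in $\Omega$ and $Z_1>\alpha_1$. Kamke's theorem now gives $\mu_1,\ldots,\mu_{k_0}$ with power sums $Z_j$, and $\mu_i\le Z_1<T$. As the matrix $(c_{ji})$ is invertible over $\QQ$, we get $\sum_i\bb(\mu_i)=z''$. Finally, add copies of $\bb(0)=0$ to reach $k$ summands.
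\end{proof}

\section{Asymptotic Halphen Theorem}\label{sec:main}

We begin by constructing abelian varieties with a prescribed Euler characteristic polynomial. We then prove the two cases of Theorem \ref{thm:exist} and the inequalities of Theorem \ref{thm:ineq}, and we combine them in the last subsection.

\subsection{Abelian Varieties Attached to Polynomials}
The next proposition is a variant of the classical construction of abelian varieties with real multiplication \cite[Section 9.2]{BL}. Such varieties were used by Borntr\"ager--Nickel \cite{BN} to realize algebraic numbers as volumes of divisors. Here we need to control two polarizations over $\ZZ$.

\begin{proposition}\label{prop:rm}
Let $f(t)=a_0t^m+a_1t^{m-1}+\cdots+a_m\in\ZZ[t]$ be irreducible over $\QQ$, with $a_0>0$ and all roots real and negative. Then there are a simple abelian variety $Y$ of dimension $m$ and ample divisors $D,H$ on $Y$ such that $\chi(D+tH)=f(t)$. In particular, $\chi(H)=a_0$ and $\chi(D)=a_m$.
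\end{proposition}

\begin{proof}
Let $P:=\operatorname{diag}(a_0,1,\ldots,1)$. Let $Q$ be the $m\times m$ matrix with first row $(a_1,\ldots,a_m)$, with entries $-1$ just below the diagonal, and with zeros elsewhere. Then $\det(tP+Q)=f(t)$. On $\Lambda:=\ZZ^m\oplus\ZZ^m$, consider the integral alternating form
$$
\psi_P\big((x,y),(x',y')\big):=x^{\mathsf T}Py'-x'^{\mathsf T}Py,
$$
and define $\psi_Q$ in the same way. The Pfaffian of $t\psi_P+\psi_Q$ is $\pm f(t)$. The endomorphism $\phi:=(QP^{-1})^{\mathsf T}\oplus P^{-1}Q$ of $\Lambda_\QQ$ satisfies
$$
\psi_Q(u,v)=\psi_P(\phi u,v)=\psi_P(u,\phi v).
$$
Both blocks of $\phi$ have the distinct positive eigenvalues $\lambda_1,\ldots,\lambda_m$, where the $-\lambda_i$ are the roots of $f$. Hence $\Lambda_\RR=V_1\oplus\cdots\oplus V_m$, where the eigenspace $V_i$ is a plane. The $V_i$ are mutually orthogonal for both forms, $\psi_P$ is nondegenerate on each of them, and $\psi_Q=\lambda_i\psi_P$ on $V_i$.

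Let $\mathfrak H_i$ be the set of complex structures $J_i$ on $V_i$ with $\psi_P(J_iu,u)>0$ for $u\ne0$. It is one sheet of a hyperboloid in $\mathfrak{sl}(V_i)$. Each $J_i$ has determinant one, so it preserves $\psi_P$. For $J=\bigoplus J_i\in\prod\mathfrak H_i$, the forms $\psi_P$ and $\psi_Q$ are therefore positive Riemann forms on the complex torus $Y:=(\Lambda_\RR,J)/\Lambda$. They are the classes of ample divisors $H$ and $D$. By Riemann--Roch, $\chi(D+tH)=f(t)$ for all integers $t\ge0$, hence for all $t$.

It remains to choose $J$ so that $Y$ is simple. Abelian subvarieties correspond to subspaces $W\subseteq\Lambda_\QQ$ such that $W_\RR$ is stable under $J$. For fixed $W$, this is a closed real analytic condition on the connected manifold $\prod\mathfrak H_i$. There are only countably many $W$. By Baire's theorem, it suffices to show that a nonzero $W$ for which $W_\RR$ is stable under every $J$ equals $\Lambda_\QQ$.

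Such a space $W_\RR$ is stable under all differences $J_i-J_i'$, extended by zero to $\Lambda_\RR$. These differences span $\mathfrak{sl}(V_i)$, which generates the algebra $\operatorname{End}(V_i)$. So $W_\RR$ is a sum of some of the $V_i$, and in particular $W$ is stable under $\phi$. The characteristic polynomial of $\phi|_W$ is rational and $f$ is irreducible, so every $\lambda_i$ is an eigenvalue of $\phi|_W$. Thus $W=\Lambda_\QQ$.
\end{proof}

\subsection{Case of Strongly Log-Concave Sequences}
We prove Theorem \ref{thm:exist} in case (a). In both cases of the theorem, the ratios $e_j/e_{j-1}$ decrease with $j$. So (\ref{eq:large}) gives
\begin{equation}\label{eq:ratios}
e_j\ge Ce_{j-1}\quad\text{for }1\le j\le n-1,\qquad\text{and}\qquad e_0\ge C^2 .
\end{equation}

Put $M:=4\cdot n!$ and $p:=m^2M+1$, and fix an odd positive integer $\ell\ge c(m,p)$, with $c(m,p)$ as in Lemma \ref{lem:simple}. These numbers depend only on $n$, as do all implied constants in this subsection. By (\ref{eq:residue}), there are $\mu_1,\ldots,\mu_\nu\in\{1,\ldots,m\}$ with $\nu\le mM$ such that
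$$
e':=(e_0,\ldots,e_n)+\sum_{i=1}^\nu\bb(\mu_i)\equiv(0,\ldots,0,2)\pmod M .
$$
Consider the polynomial
$$
f(t):=\ell t^m+\sum_{j=0}^ne_j'\binom{t}{n-j}=a_0t^m+a_1t^{m-1}+\cdots+a_m .
$$
Since $n!\binom ti\in\ZZ[t]$ for $i\le n$, we have $f\in\ell t^m+2+4\ZZ[t]$. By Eisenstein's criterion at the prime $2$, the polynomial $f$ is irreducible over $\QQ$.

Next we check that its roots are real. We have $e_j'=e_j+O(1)$ and $a_m=e_n'$. For $j\le n-1$, we have $a_{j+1}=e_j'/(n-j)!+O(e_0'+\cdots+e_{j-1}')$. By (\ref{eq:ratios}) and $e_n\ge C$, it follows that
$$
a_{j+1}=\big(1+O(1/C)\big)\frac{e_j}{(n-j)!}\quad\text{for }0\le j\le n .
$$
Consequently
$$
\frac{a_1^2}{a_0a_2}\ge\big(1+O(1/C)\big)\frac{C}{\ell\cdot n\cdot n!},\qquad
\frac{a_{j+1}^2}{a_ja_{j+2}}=\big(1+O(1/C)\big)\frac{n-j+1}{n-j}\cdot\frac1{\rho_j}\quad\text{for }1\le j\le n-1 .
$$
As $\rho_j\le1/4$, the coefficients are positive and satisfy (\ref{eq:kurtz}) when $C$ is large. Hence all roots of $f$ are real and negative.

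Let $Y,D,H$ be given by Proposition \ref{prop:rm}. Then $\chi(H)=\ell$ and $\chi(D)=e_n'\ge C$. For $C\ge c(m,p)$, Lemma \ref{lem:simple} shows that $H$ and $D$ are $p$-jet ample. Blow up any $\nu$ distinct points of $Y$. Since $\nu\le\sum\mu_i\le p-1$, the divisors $\pi^*H-\sum E_i$ and $\pi^*D-\sum\mu_iE_i$ are very ample by Lemma \ref{lem:jet}. Finally, $K_Y=0$ and $\chi(tH)=\ell t^m$, so the vector $\hat e$ in (\ref{eq:ehat}) equals $e'$. By Proposition \ref{prop:blowup}, the vector $(e_0,\ldots,e_n)$ is realizable. \qed

\subsection{Case of Comparable Ratios}
We prove Theorem \ref{thm:exist} in case (b). If it fails, then there is a sequence of vectors $e=(e_0,\ldots,e_n)$, none of them realizable, that satisfy (b) and satisfy (\ref{eq:large}) with $C\to\infty$. All limits below are taken along this sequence. By (\ref{eq:large}) and (\ref{eq:ratios}),
$$
r:=e_1/e_0\to\infty\qquad\text{and}\qquad s:=e_0^2/e_1\to\infty .
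$$
We may assume that every $\rho_j$ converges. Since $e_j=sr^{j+1}\prod_{1\le i<j}\rho_i^{j-i}$, the limits
$$
v_{j+1}:=\lim\frac{(j+1)!\,e_j}{sr^{j+1}}\qquad(0\le j\le n)
$$
exist and are positive. We have $v_1=1$ and $v_2=2$, and we put $v_0:=1/4$. The sequence $v=(v_0,\ldots,v_m)$ is strictly log-concave, because $v_0v_2<v_1^2$ and
$$
\frac{v_jv_{j+2}}{v_{j+1}^2}=\frac{j+2}{j+1}\lim\rho_j<1\quad\text{for }1\le j\le n-1 .
$$

\medskip

We first choose an $m$-fold $Y$, which will be the same for all members of the sequence. Let $k,T_0,U$ be as in Lemma \ref{lem:kamke}. Fix $u\in U$, and fix $\delta>0$ with $\delta k(m+3)^m<1/8$. For $\theta>0$, the open set
$$
U_\theta:=\Big\{x\in\RR^{m+1}\ \Big|\ x_0>\frac18\ \text{ and }\ \Big(\frac{x_j-v_j}{\delta\theta^j}\Big)_{1\le j\le m}\in U\Big\}
$$
contains the point $v(\theta):=(v_0,\,v_1+\delta\theta u_1,\,\ldots,\,v_m+\delta\theta^mu_m)$. Let $\tau_\theta$ be the linear automorphism of $\RR^{m+1}$ given by $\tau_\theta(w)_j=\sum_{i\le j}\binom ji\theta^{j-i}w_i$. As $\theta\to0$, the point $\tau_\theta^{-1}(v(\theta))$ tends to $v$. Fix $\theta>0$ such that this point is positive and strictly log-concave. Applying Lemma \ref{lem:huh} to $\tau_\theta^{-1}(U_\theta)$, we obtain $Y,F,G$ such that the numbers
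$$
x_j:=(F+\theta G)^j\cdot G^{m-j}\qquad(0\le j\le m)
$$
form a point of $U_\theta$. Write $F=\lambda F_1$ and $G=\gamma G_1$, where $\lambda,\gamma>0$, the divisors $F_1,G_1$ are very ample, and $H^i(Y,aG_1)=0$ for all $i,a>0$.

\medskip

For a member of the sequence, put $T:=\lfloor\theta r\rfloor$, $q:=\lfloor\delta s\rfloor$, and
$$
A:=\Big\lfloor\frac{\gamma s^{1/m}}{m+3}\Big\rfloor G_1,\qquad H:=(m+3)A,\qquad D:=\lfloor\lambda rs^{1/m}\rfloor F_1+TH .
$$
Then $s^{-1/m}H\to G$ and $r^{-1}s^{-1/m}D\to F+\theta G$. By Riemann--Roch, the left side of (\ref{eq:ehat}) equals
$$
\sum_{a\ge1,\ b\ge0,\ a+b\le m}\frac{t^b}{a!\,b!}\,D^a\cdot H^b\cdot\eta_{m-a-b},
$$
where $\eta_i\in H^{2i}(Y,\QQ)$ are fixed classes with $\eta_0=1$. The number $\hat e_j$ is the $(n-j)$-th finite difference of this polynomial at $t=0$. Only the terms with $b\ge n-j$ contribute, and they have $a\le j+1$. Each intersection number in the sum is $O(sr^a)$. Hence
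$$
\hat e_j=\frac{D^{j+1}\cdot H^{n-j}}{(j+1)!}+O(sr^j),\qquad\text{and so}\qquad\frac{(j+1)!\,\hat e_j}{sr^{j+1}}\to x_{j+1}.
$$
Define $z=(z_1,\ldots,z_m)\in\ZZ^m$ by $z_{j+1}:=\hat e_j-e_j$. We get
$$
\Big(\frac{j!\,z_j}{qT^j}\Big)_{1\le j\le m}\longrightarrow\Big(\frac{x_j-v_j}{\delta\theta^j}\Big)_{1\le j\le m}\in U .
$$
Moreover, $\nu:=A^m$ satisfies $\nu/s\to x_0/(m+3)^m>\delta k$.

Far enough along the sequence, we therefore have $q\ge1$, $T\ge T_0$, and $\nu\ge qk$, and Lemma \ref{lem:kamke} applies to $z$. Adding zero summands, we can write $z=\sum_{i=1}^\nu\bb(\mu_i)$ with $0\le\mu_i\le T$. Blow up the $\nu$ intersection points of $m$ general members of $|A|$. By Lemma \ref{lem:grid}, the divisor $\pi^*H-\sum E_i$ is very ample, and
$$
\pi^*D-\sum\mu_iE_i=\lfloor\lambda rs^{1/m}\rfloor\pi^*F_1+\Big(T\pi^*H-\sum\mu_iE_i\Big)
$$
is base point free and big. By Proposition \ref{prop:blowup}, the vector $\hat e-z=e$ is realizable. This contradiction finishes the proof of Theorem \ref{thm:exist}. \qed

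\subsection{Inequalities for Hilbert Coefficients}
We prove Theorem \ref{thm:ineq}. The lower bounds in (1) and (2) follow from Kodaira vanishing, since
$$
e_j+e_{j-1}=\chi(K_{X_j}+H)=h^0(K_{X_j}+H)\ge0 .
$$
For the upper bounds, let $\cN:=N_{X/\PP^N}(-1)$, and let $\cJ$ be the bundle of first jets of $\cO_X(1)$. The exact sequence
$$
0\longrightarrow\cJ^*\longrightarrow\cO_X^{\oplus N+1}\longrightarrow\cN\longrightarrow0
$$
shows that $\cN$ and $\cJ$ are globally generated. Since $c(\cJ)=(1+H)\,c(\Omega_X(1))$, we have
\begin{equation}\label{eq:chern}
\begin{aligned}
R&:=c_1(\cN)=c_1(\cJ)=K_X+(n+1)H,\\
S&:=c_2(\cN)=R^2-c_2(\cJ)=R^2-c_2(X)-nK_XH-\tbinom{n+1}{2}H^2 .
\end{aligned}
\end{equation}
The bundle $\cN$ restricts to the corresponding bundle of a general linear section. Put
$$
a:=RH^{n-1},\qquad b:=R^2H^{n-2},\qquad u:=SH^{n-2}.
$$
Then $0\le u\le b$, as $\cN$ and $\cJ$ are globally generated. Adjunction on $X_1$, and Noether's formula together with (\ref{eq:chern}) on $X_2$, give
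\begin{equation}\label{eq:ab}
a=2e_0+2e_1>0,\qquad 2b-u=12e_2+8a-12e_0 .
\end{equation}

\medskip

\noindent\emph{Proof of} (1). The Hodge index theorem gives $b\le a^2/e_0$. By (\ref{eq:ab}) and $u\ge0$,
$$
12e_2\le\frac{2a^2}{e_0}-8a+12e_0=\frac{8e_1^2}{e_0}+4e_0 .
$$

\medskip

\noindent\emph{Proof of} (2). We may assume that $n=3$. Put $c:=R^3\ge0$ and $w:=SR\ge0$. We claim that
\begin{equation}\label{eq:key}
4a(c-w)\le(2b-u)^2 .
\end{equation}
This is clear if $c=0$. If $u=0$, it follows from the Khovanskii--Teissier inequality $ac\le b^2$ (see \cite[Section 1.6]{Lazarsfeld}). Assume that $c,u>0$, and let $k$ be the rank of $\cN$. A general map $\cO_X^{\oplus k}\to\cN$ has corank at most one everywhere, since the locus of corank two has expected codimension four. View this map as a general section of the globally generated bundle $\cN\boxtimes\cO(1)$ on $X\times\PP^{k-1}$. Its zero locus $\Sigma$ is smooth of dimension two, and it maps bijectively onto a divisor in $|R|$. As $R$ is nef and big, $\Sigma$ is connected.

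Let $\tau$ be the hyperplane class of $\PP^{k-1}$. Then $[\Sigma]=\sum_ic_i(\cN)\tau^{k-i}$, so on $\Sigma$ we have
$$
H^2=a,\qquad RH=b,\qquad R^2=c,\qquad H\tau=u,\qquad R\tau=w .
$$
The class $\tau$ is nef and nonzero on $\Sigma$, and it is orthogonal to $R-\lambda H$ for $\lambda:=w/u$. The Hodge index theorem on $\Sigma$ yields $c-2\lambda b+\lambda^2a\le0$. Therefore
$$
c-w\le\lambda(2b-u)-\lambda^2a\le\frac{(2b-u)^2}{4a},
$$
which proves (\ref{eq:key}).

By Riemann--Roch and (\ref{eq:chern}),
$$
24e_3=K_X\cdot c_2(X)=(R-4H)(R^2-S-3RH+6H^2)=(c-w)-3(2b-u)-(b-u)+18a-24e_0 .
$$
Using (\ref{eq:key}) and $u\le b$, and completing the square, we obtain
$$
24e_3\le\frac{(2b-u-6a)^2}{4a}+9a-24e_0=\frac{2(3e_2+e_1-2e_0)^2}{e_0+e_1}+18e_1-6e_0,
$$
where the last equality comes from (\ref{eq:ab}).

\medskip

\noindent\emph{Proof of} (3). We start with estimates that hold for every $j$; compare \cite{LV}. Put $L:=R+H$ and $\kappa_j:=L^jH^{n-j}$. As $R$ is nef, the sequence $\kappa_j$ is positive and nondecreasing. It is log-concave by the Khovanskii--Teissier inequalities. We have $\kappa_0=e_0$ and $\kappa_1=2e_1+3e_0$.

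We now work on $X_j$, with its own jet bundle $\cJ$, and we write $c_i:=c_i(\Omega_{X_j})$. Implied constants depend only on $j$. By \cite[Theorem 2.5 and Corollary 2.6]{DPS}, the Schur classes of degree $j$ of the nef bundle $\cJ$ are nonnegative, and
$$
0\le c_{i_1}(\cJ)\cdots c_{i_k}(\cJ)\cdot H^l\le R^{j-l}H^l\le\kappa_{j-l}\qquad\text{whenever }i_1+\cdots+i_k+l=j .
$$
Each $c_i$ is a universal polynomial in $H$ and the Chern classes of $\cJ$, and it is congruent to $c_i(\cJ)$ modulo $H$. So a Chern number of $\Omega_{X_j}$ differs from the same Chern number of $\cJ$ by $O(\kappa_{j-1})$. In particular $c_1^j=\kappa_j+O(\kappa_{j-1})$. By Riemann--Roch and log-concavity,
\begin{equation}\label{eq:crude}
e_j=O(\kappa_j)\qquad\text{and}\qquad\kappa_j\le e_0\,(3+2e_1/e_0)^j .
\end{equation}

For $j\ge2$, consider the double cover of $X_j$ branched along a smooth divisor $B\in|2(j+2)H|$. Its canonical class is the pullback of the ample class $L$. The total Chern class of its cotangent bundle is the pullback of $c(\Omega_{X_j})(1-B/2)/(1-B)$. Yau's inequality \cite{Yau} on this cover gives
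$$
c_1^{j-2}c_2\ge\frac{j}{2j+2}\,\kappa_j-O(\kappa_{j-1}).
$$
On $X_2$, $X_3$, and $X_4$ respectively, Riemann--Roch reads
$$
12e_2=c_1^2+c_2,\qquad 24e_3=c_1c_2,\qquad 720e_4=(4c_1^2c_2-c_1^4)+3c_2^2+(c_1c_3-c_4).
$$
In the last formula, the first term is at least $\frac35\kappa_4-O(\kappa_3)$. The other two terms are at least $-O(\kappa_3)$, since they are nonnegative for $\cJ$. Thus $\kappa_j=O(|e_j|+\kappa_{j-1})$ for $1\le j\le4$. If $j\le 4$ and $e_0\le\cdots\le e_j$, then induction gives $\kappa_j=O(e_j)$. By (\ref{eq:crude}),
$$
e_{j-1}e_{j+1}=O(\kappa_{j-1}\kappa_{j+1})=O(\kappa_j^2)=O(e_j^2).
$$
This completes the proof of Theorem \ref{thm:ineq}. \qed

\subsection{Surfaces, Threefolds, and Counting}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\eps\le1/4$. Put $r:=e_1/e_0\ge C$, so that $e_j=\xi_je_0r^j$. For a realizable vector, Theorem \ref{thm:ineq} gives
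$$
-\frac1r\le\xi_2\le\frac23+\frac1{3r^2},\qquad
-\frac{\xi_2}{r}\le\xi_3\le\frac{(3\xi_2r^2+r-2)^2}{12(r+1)r^3}+\frac{3r-1}{4r^3}=\frac34\xi_2^2+O(1/r).
$$
This proves the necessary conditions. For the converse in (1), note that $\rho_1=\xi_2$. We apply Theorem \ref{thm:exist}(a) if $\xi_2\le1/4$, and Theorem \ref{thm:exist}(b) otherwise. In (2), we have in addition $\eps\le\rho_2=\xi_3/\xi_2^2\le\frac34-\eps$, as well as $e_2/e_1\ge\eps C$ and $e_3\ge\eps C^3$. So Theorem \ref{thm:exist}(b) applies when $C$ is large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
Put $r:=(g-1)/d$. By Theorem \ref{thm:main}, the ratio $h_2(d,g)/(dr^2)$ tends to $2/3$. Likewise, $h_3(d,g)/(d^2r^5)$ tends to the area $\int_0^{2/3}\frac34x^2\,dx=2/27$.

For general $n$, (\ref{eq:crude}) gives $e_j=O(dr^j)$ when $r\ge1$. Hence $h_n(d,g)=O(\prod_{j=2}^ndr^j)$. Conversely, let $C=C(n,1/10)$ be as in Theorem \ref{thm:exist}, and assume that $4^nC\le r\le d/C$. Choose $e_2,\ldots,e_n$ successively so that $1/4\le\rho_j\le1/2$ for all $j$. The number of choices for $e_j$ has order $dr^j$, and all resulting vectors are realizable by Theorem \ref{thm:exist}(b). So in this range
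$$
h_n(d,g)\asymp\prod_{j=2}^ndr^j=d^{n-1}r^{(n-1)(n+2)/2}.
$$
Summing over all $g$ with $d/(2C)\le r\le d/C$ gives the lower bound for $h_n(d)$. For the upper bound, recall that $2e_1\le d(d-3)$. Then (\ref{eq:crude}) gives $e_j=O(d^{j+1})$ for $1\le j\le n$, and $\sum_{j=1}^n(j+1)=n(n+3)/2$.
\end{proof}

\section{Open Problems}\label{sec:open}

Let $\Xi_n\subseteq\RR^{n-1}$ be the set of limit points of $(\xi_2,\ldots,\xi_n)$ along sequences of smooth $n$-folds with $e_1/e_0\to\infty$. By our results,
$$
\Xi_2=[0,\tfrac23]\qquad\text{and}\qquad\Xi_3=\{(x,y)\mid 0\le x\le\tfrac23,\ 0\le y\le\tfrac34x^2\}.
$$
The pattern $\rho_j\le\frac{j+1}{j+2}$ stops at this point. For a complete intersection of two hypersurfaces of degree $k\to\infty$, we have $e_j\sim(2^{j+2}-2)k^{j+2}/(j+2)!$, so $\rho_3$ tends to $217/270>4/5$.

\begin{problem}
Determine $\Xi_n$ for $n\ge4$. Does Theorem \ref{thm:main} extend to the interior of $\Xi_n$?
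\end{problem}

For surfaces, the two cases of Theorem \ref{thm:exist} together cover all values $0<\rho_1\le\frac23-\eps$. For threefolds, they leave out the vectors for which one of $\rho_1,\rho_2$ is very small and the other exceeds $1/4$. These have density zero in Corollary \ref{cor:count}, but they may contain gaps.

\begin{problem}
Does Theorem \ref{thm:exist}(b) remain true without the lower bound $\rho_j\ge\eps$?
\end{problem}

Finally, Theorem \ref{thm:main} does not treat the ends of the range of the sectional genus, where $g/d$ or $d^2/g$ stays bounded. A full analogue of the Gruson--Peskine theorem would have to include them.

\begin{problem}
Does $h_2(d)/d^5$ converge as $d\to\infty$? If so, find the limit.
\end{problem}

\end{document}
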